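\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hmarginratio=1:1,hscale=0.75]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{counter}{Counter}
\newtheorem{lem}[counter]{Lemma}
\newtheorem{defn}[counter]{Definition}
\newtheorem{thm}[counter]{Theorem}
\newtheorem{prop}[counter]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[counter]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\pd}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

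\begin{document}

\title[Partial regularity of the weak Calabi flow]{Maximal monotone operators and the Calabi flow with torus symmetry: partial regularity and hidden singularity in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weak Calabi flow, toric manifold, fourth-order parabolic equation, Radon measure, hidden singularity, partial regularity}

\begin{abstract}
We study
\[
u_t=\pd_{ij}u^{ij}+\bar S,\qquad u(0)=u^0,
\]
the Calabi flow of torus-invariant metrics on a toric manifold or a complex torus of any dimension $n$. Its global weak solution is the $L^2$ gradient flow of a convex functional of the measure $D^2u$. We prove that, at every positive time, this solution is smooth and classical outside a closed subset of the moment polytope of Hausdorff dimension at most $n-1$. On the complex torus the bound is $n-\frac32$, and every weak flow is smooth after a time depending only on $n$ and converges exponentially to the flat metric. This proves Donaldson's convergence conjecture for these metrics with no curvature assumption. On a toric manifold with an extremal metric, the flow converges smoothly on compact subsets of the open polytope. For $n\ge3$ this does not extend to the boundary: there are weak flows of finite Mabuchi energy whose potentials are unbounded at all times.
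\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
To find a canonical metric in a K\"ahler class of a compact manifold $X$, \textsc{Calabi} \cite{Calabi} proposed to move the K\"ahler potential with speed $S-\bar S$, where $S$ is the scalar curvature and $\bar S$ is its average. The resulting equation is parabolic of fourth order and has no maximum principle. It is solvable for a short time \cite{CH}. \textsc{Chen} conjectured that it is solvable for all time, and \textsc{Donaldson} \cite{Don04} conjectured that it converges to a metric of constant scalar curvature whenever the class contains one. The flow can be continued as long as $S$ is bounded \cite{CC}, or bounded in $L^p$ for some $p>n=\dim_{\mathbb C}X$ \cite{LZZ}. On surfaces a bound on the Sobolev constant suffices \cite{LWZ}. In general, however, Chen's conjecture is false: a finite-time singularity on $\mathbb{CP}^{10}$ was recently constructed in \cite{OAI}.

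A global theory in all dimensions must therefore deal with weak solutions. \textsc{Streets} \cite{St1,St2} constructed one by minimizing movements, and \textsc{Berman, Darvas and Lu} \cite{BDL} realized it in the finite energy space $\mathcal E^2$. This \emph{weak Calabi flow} exists for all time and agrees with the smooth flow while the latter exists. It converges in an $L^1$-type distance when the Mabuchi energy has a minimizer. It is defined only as a curve in a metric space, which leaves two questions.
\begin{enumerate}[(Q1)]
\item Does the weak flow consist of K\"ahler metrics that solve the equation, at least outside a small singular set?
\item Does it become smooth, and converge smoothly, when a canonical metric exists?
\end{enumerate}
For torus-invariant metrics there are answers when $n=2$. On complex $2$-tori, \textsc{Feng and Huang} \cite{FH} proved global existence and convergence, and \textsc{Huang} \cite{Huang} proved that weak flows of finite energy are smooth for $t>0$. Interior estimates for smooth flows on toric surfaces are in \cite{CHS}. On tori of higher dimension, \cite{FH} obtains convergence only under a uniform curvature bound. We know of no regularity result for the weak flow from arbitrary data when $n\ge3$. Here we address both questions for torus-invariant metrics in every dimension.

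\subsection{Formal observations and abstract setup}
We treat two cases together.
\begin{itemize}
\item[(P)] $X$ is a compact toric manifold, $\Omega=\{x\in\R^n:\ell_a(x)>0,\ a=1,\dots,d\}$ is its open Delzant polytope, and $u_*=\sum_a\ell_a\log\ell_a$.
\item[(T)] $X=\mathbb C^n/(\Z^n+i\Z^n)$, the metrics are invariant under imaginary translations, $\Omega=\bar\Omega=\R^n/\Z^n$, and $u_*=|x|^2/2$. Potentials are functions $u$ on $\R^n$ with $u-u_*$ periodic.
\end{itemize}
Set
\begin{align*}
\CC&:=\{u\text{ convex}:\ u-u_*\in L^2(\Omega)\},\\
\Ss&:=\{u:\ u-u_*\in C^\infty(\bar\Omega),\ D^2u\ge c\,D^2u_*\text{ for some }c>0\}.
\end{align*}
By the Legendre transform, $\Ss$ parametrizes the smooth invariant K\"ahler potentials \cite{Guillemin,Abreu}. With a suitable normalization the scalar curvature is $S(u)=-\pd_{ij}u^{ij}$, where $(u^{ij})=(D^2u)^{-1}$, and the Calabi flow reads
\begin{equation}\label{maineq}
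u_t=\pd_{ij}u^{ij}+\bar S,\qquad u(0)=u^0 .
\end{equation}
We write $H:=(D^2u_*)^{-1}$, $S_*:=S(u_*)$ and $A:B:=\tr(AB)$. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(\Omega)$. In case (T) we have $H=I$ and $S_*=\bar S=0$.

\medskip\noindent{\bf Observation 1.}
Equation \eqref{maineq} is the $L^2$ gradient flow of the Mabuchi energy, which is the convex functional $-\int\log\det D^2u$ plus a linear term \cite{Don02}. So we expect a maximal monotone operator and a bound for $\|u_t\|$. When $n=1$ in case (T), the function $f=u-u_*$ solves $f_t=[(f_{xx}+1)^{-1}]_{xx}$. Apart from the exponent, this is the vicinal surface equation studied in \cite{GLLX}.

\medskip\noindent{\bf Observation 2.}
The energy and its first variation control $D^2u$ and $(D^2u)^{-1}$ only in $L^1$. Both must be allowed to be Radon measures, and only their absolutely continuous parts can be inverse to each other.

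\medskip\noindent{\bf Observation 3.}
In case (T), put $E:=D^2u+(D^2u)^{-1}-2I\ge0$. Then
\[
f_t+\Delta^2f=\pd_{ij}E^{ij},\qquad \frac12\frac{\mathrm d}{\mathrm dt}\|f\|^2=-\int_\Omega\tr E\dd x .
\]
The total mass of the nonlinearity is thus equal to the dissipation, which is of second order in $f$. This remains meaningful when $E$ is a measure. It suggests that a solution close to a quadratic polynomial in $L^\infty$ behaves like a solution of the linear equation, even if its Hessian is not known to be bounded.

\medskip
We now make these notions precise. For a measure $\mu$, let $\mu_\|$ be the density of its absolutely continuous part and $\mu_\bot$ its singular part. For a convex function $u$ we always write
\[
M:=(D^2u)_\|,\qquad W:=M^{-1}\quad\text{where }M>0 .
\]

\begin{defn}\label{defF}
For matrices $B>0$ and $N\ge0$ let $\gamma(B,N):=B:N-n-\log\det(BN)\in[0,+\infty]$. For a continuous positive definite field $B$ and a convex function $u$, define the nonnegative measure
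\[
\Gamma_B(u):=\gamma(B,M)\dd x+B:(D^2u)_\bot .
\]
For $u\in\CC$ set
\[
\F(u):=\Gamma_H(u)(\Omega)+\la S_*-\bar S,u-u_*\ra ,
\]
and set $\F:=+\infty$ on the rest of $u_*+L^2(\Omega)$.
\end{defn}

Note that $\gamma(H,M)\ge\frac12H:M-n$. Hence $\F(u)<\infty$ implies $\int H:\mathrm dD^2u<\infty$, $M>0$ a.e., and $\log\det(HM)\in L^1(\Omega)$. In that case
\begin{equation}\label{FL}
\F(u)=L(u)-\int_\Omega\log\det(HM)\dd x,\qquad
L(u):=\int_\Omega H:\mathrm dD^2u-n|\Omega|+\la S_*-\bar S,u-u_*\ra .
\end{equation}
The functional $L$ is affine, and it is constant in case (T). Since $\pd_{ij}H^{ij}=-S_*$,
\begin{equation}\label{Lcomp}
L(u+\vph)-L(u)=-\bar S\int_\Omega\vph\dd x
\end{equation}
whenever $\vph$ has compact support and $D^2\vph$ is a measure.

\begin{defn}\label{defVI}
A \emph{variational inequality solution} of \eqref{maineq} is a curve $u:[0,\infty)\to\CC$, continuous in $L^2$ and locally Lipschitz on $(0,\infty)$, such that $u(0)=u^0$ and
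\begin{equation}\label{vi}
\F(u)\le\F(v)+\la u_t,v-u\ra\qquad\text{for a.e. }t>0\text{ and all }v\in\CC .
\end{equation}
Its \emph{singular set} $\Sigma$ is the relatively closed set of points of $\Omega\times(0,\infty)$ that have no neighborhood in which $u$ is a smooth solution of \eqref{maineq} with $D^2u>0$. We write $\Sigma_t:=\{x:(x,t)\in\Sigma\}$.
\end{defn}

\begin{defn}\label{defms}
A \emph{measure solution} in an open space-time cylinder is a pair $(u,\bW)$ with the following properties.
\begin{enumerate}[(i)]
\item $u$ is continuous and convex in $x$, $u_t\in L^2_{\rm loc}$, and $M>0$ a.e.
\item $\bW$ is a positive semidefinite matrix-valued Radon measure on the cylinder, $\bW_\|=M^{-1}$, and $u_t=\pd_{ij}\bW^{ij}$ in the sense of distributions.
\item There are functions $u_k$, convex in $x$ and with $u_k,Du_k,D^2u_k$ continuous, such that $u_k\to u$ locally uniformly and $\bW:D^2u_k\to n\dd x\dd t$ weakly-$*$ as measures.
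\end{enumerate}
\end{defn}

The singular parts of $D^2u$ and $\bW$ are the \emph{hidden singularities} of the solution. Condition (iii) says that they contribute nothing to the product $\bW:D^2u$.

Every $u^0\in\CC$ has a unique variational inequality solution, which is the weak Calabi flow (Theorem \ref{exist} and Remark \ref{ident}). Our main results about it hold for every $u^0\in\CC$ and every $n$, except that the last one is an example.
\begin{itemize}
\item The function $u-\bar St$ is a measure solution (Theorem \ref{measure}), and measure solutions that are uniformly close to a quadratic are smooth (Theorem \ref{epsreg}).
\item For \emph{every} $t>0$, the Hausdorff dimension of $\Sigma_t$ is at most $n-1$ in case (P) and at most $n-\frac32$ in case (T) (Theorem \ref{partial}). This answers (Q1).
\item In case (T) the flow is smooth for $t\ge T(n)$ and converges exponentially (Theorem \ref{torus}). So (Q2) has a positive answer, and Donaldson's conjecture holds in the setting of \cite{FH}.
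\item In case (P) the answer to (Q2) is positive on compact subsets of $\Omega$ (Theorem \ref{toric}). It is negative on $X$ for every toric manifold with $n\ge3$ (Theorem \ref{never}).
\end{itemize}

\subsection{Overview of the method and related work}
Our starting point is the method of \textsc{Gao, Liu, Lu and Xu} \cite{GLLX}. They define a convex energy through the absolutely continuous part of a second derivative, regard its sub-differential as a maximal monotone operator in $L^2$, and recover the equation by testing the variational inequality with perturbations that stay in the domain. Their perturbations are made by truncating $w_{hh}$ from below. A Hessian cannot be truncated when $n\ge2$. We use convex combinations instead, and we obtain the missing part of the equation as a Lagrange multiplier for the convexity constraint; compare \cite{Lions}. This multiplier is the singular part of $\bW$. Extensions of the Mabuchi energy and of the affine area to nonsmooth convex functions appear in \cite{Don02,ZZ,TW}, and the $L^2$ geometry of smooth toric Calabi flows was exploited in \cite{Sz}.

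The step from measure solutions to smooth ones is the main new point. Theorem \ref{epsreg} is a fourth-order parabolic counterpart of Savin's theorem on small perturbation solutions \cite{Savin}. Since no comparison principle is available, we use the blow-up method of the calculus of variations \cite{Evans,AG}. The integrand $-\log\det$ satisfies none of the usual growth conditions, and convexity of $u$ takes their place: it makes $Du$ uniformly close to the gradient of the quadratic, so the measure-valued error terms come with a small coefficient. Unlike the smoothing theorem for rough data in \cite{HZ}, ours assumes no bound on the metric. Some flatness is necessary, because Pogorelov's examples show that solutions of $\det D^2u=1$ obey no interior $C^2$ estimate when $n\ge3$. To estimate the dimension of $\Sigma_t$ we prove a fractional differentiability estimate for the Hessian, in the spirit of \cite{Mingione}.

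We do not treat metrics without torus symmetry. We also leave open whether $\Sigma$ can be nonempty when $n\ge3$, and whether in case (P) a flow with smooth initial data is smooth up to $\pd\Omega$ at large times.

Section \ref{secVI} constructs the variational inequality solution and Section \ref{secMS} identifies its equation. Sections \ref{secEps} and \ref{secDim} contain the regularity theory, and Section \ref{secLong} treats large times.

\subsection{Preliminaries}
We use the following known results.

\begin{thm}[{\cite[Theorems 3.1 and 3.2]{Brezis}, \cite{Bruck}}]\label{brezis}
Let $\F$ be proper, convex and lower semicontinuous on a Hilbert space, and let $u^0$ lie in the closure of its domain. There is exactly one continuous curve $u$ on $[0,\infty)$, locally Lipschitz on $(0,\infty)$, with $u(0)=u^0$ and $-u_t\in\pd\F(u)$ a.e. The inclusion holds at every $t>0$ for the right derivative, whose norm is nonincreasing. If $\F$ has a minimizer, then $u(t)$ converges weakly to a minimizer as $t\to\infty$.
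\end{thm}

For $w\in\Ss$ we have $S(w)\in C^\infty(\bar\Omega)$, and Donaldson's integration by parts formula \cite[Section 3.3]{Don02} gives
\begin{equation}\label{ibp}
\int_\Omega\big(w^{ij}\vph_{ij}+S(w)\vph\big)\dd x=\int_{\pd\Omega}\vph\dd\sigma\qquad\text{for }\vph\in C^\infty(\bar\Omega).
\end{equation}
The measure $\sigma$ does not depend on $w$, and the right side is zero in case (T).

Convex functions that are bounded in $L^1_{\rm loc}$ are locally uniformly Lipschitz. If they converge in $L^1_{\rm loc}$, then they converge locally uniformly, their gradients converge a.e., their Hessians converge weakly-$*$, and limits of subgradients are subgradients. A convex function is twice differentiable a.e., with Hessian $M$.

Finally we need the interior Schauder estimate \cite{DZ}. Suppose that $w,D^2w\in L^2$ and
\begin{equation}\label{schauder}
w_t+\pd_{ij}\big(a^{ijkl}w_{kl}\big)=\pd_{ij}g^{ij}
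\end{equation}
in a cylinder, where $a$ is uniformly elliptic and $a,g$ are $C^\alpha$ for the parabolic distance $|x-x'|+|t-t'|^{1/4}$. Then in any smaller cylinder $\|D^2w\|_{C^\alpha}\le C(\|w\|_{L^2}+\|g\|_{C^\alpha})$.

Throughout, $\eta_\delta$ is an even nonnegative mollifier supported in $B_\delta$.

\section{Existence of the variational inequality solution}\label{secVI}

\subsection{Lower semicontinuity}

\begin{prop}\label{lsc}
Let $B$ be a continuous positive definite field on an open set $O$. If convex functions $u_j$ converge to $u$ locally uniformly in $O$, then
\[
\Gamma_B(u)(O)\le\liminf_{j}\Gamma_B(u_j)(O).
\]
\end{prop}

\begin{proof}
We may assume that the lower limit is a finite limit and that $\Gamma_B(u_j)$ converges weakly-$*$ to a measure $\mu$. For every constant matrix $B'>0$,
\[
\gamma(B,N)=(B-B'):N+\log\det(B'B^{-1})+\gamma(B',N).
\]
Hence $\Gamma_B(u_j)\ge(B-B'):D^2u_j+\log\det(B'B^{-1})\dd x$, and in the limit
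\[
\mu\ge(B-B'):D^2u+\log\det(B'B^{-1})\dd x .
\]
Taking densities, and then the supremum over a countable dense set of $B'$, gives $\mu_\|\ge\gamma(B,M)$. Taking singular parts and letting $B'\to0$ gives $\mu_\bot\ge B:(D^2u)_\bot$. Thus $\Gamma_B(u)(O)\le\mu(O)\le\lim_j\Gamma_B(u_j)(O)$.
\end{proof}

\subsection{Smooth approximation and the sub-differential}
Let $s_k:=1-1/k$ for $k\ge2$, and in case (P) fix a probability density $\rho\in C_c^\infty(\Omega)$. For $u\in\CC$ define
\begin{equation}\label{uk}
u_k(x):=\int u\big(s_kx+(1-s_k)y\big)\rho(y)\dd y\quad\text{in case (P)},\qquad u_k:=u*\eta_{1/k}\quad\text{in case (T)}.
\end{equation}

\begin{lem}\label{approx}
The functions $u_k$ belong to $\CC$ and are smooth up to $\pd\Omega$. They converge to $u$ in $L^2$ and locally uniformly, $D^2u_k\to M$ a.e., and
\begin{equation}\label{Huk}
\int_\Omega H:D^2u_k\dd x\le s_k^{1-n}\int_\Omega H:\mathrm dD^2u .
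\end{equation}
Moreover, there are $\tilde u_k\in\Ss$ with $\tilde u_k\to u$ in $L^2$ and $\limsup_k\F(\tilde u_k)\le\F(u)$.
\end{lem}

\begin{proof}
The convergence statements follow from the $L^2$ continuity of dilations and translations, and from the Lebesgue differentiation theorem. In case (T) both integrals in \eqref{Huk} equal $n$. In case (P), let $x,y\in\Omega$ and $x'=s_kx+(1-s_k)y$. Then $\ell_a(x')\ge s_k\ell_a(x)$. Since $D^2u_*=\sum_aD\ell_a\otimes D\ell_a/\ell_a$, it follows that $H(x)\le s_k^{-1}H(x')$. Changing variables from $x$ to $x'$ gives \eqref{Huk}.

Suppose $\F(u)<\infty$. Then $m:=\log\det M\in L^1(\Omega)$, because $\log\det H\in L^1(\Omega)$. Define $m_k$ from $m$ by \eqref{uk}. Since $\log\det$ is increasing and concave, $\log\det D^2u_k\ge2n\log s_k+m_k$. Also $m_k\to m$ in $L^1$. Together with \eqref{Huk}, this gives $\limsup\F(u_k)\le\F(u)$.

In case (T) take $\tilde u_k=s_ku_k+(1-s_k)u_*$ and use the convexity of $\F$. In case (P) let $\psi_\vep:=u_*-\sum_a(\ell_a+\vep)\log(\ell_a+\vep)$. Then $c_\vep D^2u_*\le D^2\psi_\vep\le D^2u_*$ with $c_\vep>0$, so $u_k+\psi_\vep\in\Ss$. As $\vep\to0$ we have $\psi_\vep\to0$ uniformly, and $\int H:D^2\psi_\vep\to0$ by dominated convergence. Adding $\psi_\vep$ increases the determinant. So $\tilde u_k=u_k+\psi_{\vep_k}$ has the required properties if $\vep_k\to0$ fast enough.
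\end{proof}

\begin{lem}\label{subsmooth}
For $w\in\Ss$ and $u\in\CC$,
\begin{equation}\label{bregman}
\F(u)\ge\F(w)+\la S(w)-\bar S,u-w\ra+\Gamma_{(D^2w)^{-1}}(u)(\Omega).
\end{equation}
In particular $S(w)-\bar S\in\pd\F(w)$.
\end{lem}

\begin{proof}
Let $u\in\Ss$ and $\vph=u-w$. Applying \eqref{ibp} to both $u_*$ and $w$ gives
\[
L(u)-L(w)=\int w^{ij}\vph_{ij}\dd x+\la S(w)-\bar S,\vph\ra .
\]
By \eqref{FL}, this is \eqref{bregman} with equality. For general $u$, apply this to $\tilde u_k$ and use Proposition \ref{lsc}.
\end{proof}

\subsection{The global solution}

\begin{thm}\label{exist}
For every $u^0\in\CC$ there is a unique variational inequality solution. It is continuous on $\Omega\times[0,\infty)$, we have $\pd\F(u(t))\ne\emptyset$ for every $t>0$, and $\|u_t\|$ is nonincreasing. If $u^0\in\Ss$, it coincides with the smooth Calabi flow as long as the latter exists.
\end{thm}

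\begin{proof}
The functional $\F$ is convex, $\F(u_*)=0$, and $\F$ is lower semicontinuous in $L^2$ by Proposition \ref{lsc}. By Lemma \ref{approx} the closure of its domain is $\CC$. Since \eqref{vi} means $-u_t\in\pd\F(u)$, Theorem \ref{brezis} applies. Continuity in $L^2$ and convexity give joint continuity. A smooth flow satisfies \eqref{vi} by Lemma \ref{subsmooth}.
\end{proof}

\begin{rem}\label{ident}
This solution is the weak Calabi flow of \cite{St1,BDL}. Up to a constant factor, the Legendre transform is an isometry from the invariant part of $\mathcal E^2$ onto $\CC$; see \cite{Guedj}. The extended Mabuchi energy of \cite{BDL} is the lower semicontinuous envelope of the energy of smooth potentials, and the approximations used there can be chosen invariant. By Proposition \ref{lsc} and Lemma \ref{approx}, this envelope is $\F$ up to normalization. The minimizers in the implicit Euler scheme are unique, hence invariant, so the two schemes coincide. None of the proofs below uses this identification.
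\end{rem}

\section{Existence of the measure solution}\label{secMS}

We first differentiate $\F$ along segments that stay in $\CC$.

\begin{lem}\label{first}
Let $\xi\in\pd\F(u)$. For every $v\in\CC$ with $L(v)<\infty$,
\begin{equation}\label{EL}
\int_\Omega W:(D^2v)_\|\dd x\le n|\Omega|+L(v)-L(u)-\la\xi,v-u\ra .
\end{equation}
In particular $W\in L^1(\Omega)$.
\end{lem}

\begin{proof}
Let $N=(D^2v)_\|$ and $0<s<1$. The inequality $\F((1-s)u+sv)-\F(u)\ge s\la\xi,v-u\ra$ reads
\[
\int_\Omega\frac{\log\det((1-s)M+sN)-\log\det M}{s}\dd x\le L(v)-L(u)-\la\xi,v-u\ra .
\]
The integrand is at least $\frac ns\log(1-s)$. By concavity it increases to $W:N-n$ as $s\downarrow0$. Monotone convergence gives \eqref{EL}. The choice $v=|x|^2/2$ shows that $\tr W$ is integrable.
\end{proof}

\begin{thm}\label{measure}
Let $u$ be a variational inequality solution and let $J\subset(0,\infty)$ be a compact interval. There is a measure $\bW$ such that $(u-\bar St,\bW)$ is a measure solution in the interior of $\Omega\times J$.
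\end{thm}

\begin{proof}
By Theorem \ref{exist}, \eqref{vi} and Lemma \ref{first}, the quantities $\|u_t\|$, $\F(u)$, $\int H:\mathrm dD^2u$ and $\int\tr W$ are bounded on $J$. In particular Definition \ref{defms}(i) holds.

\medskip\noindent{\bf Step 1. The multiplier.}
Let $\mathcal A$ be the affine space of functions $v$ such that $v,Dv,D^2v$ are continuous on $\bar\Omega\times J$, with $v-u_*$ periodic in case (T). On $\mathcal A$ consider the affine functional
\[
\Lambda(v):=\int_J\Big(n|\Omega|+L(v)-L(u)+\la u_t,v-u\ra-\int_\Omega W:D^2v\dd x\Big)\dd t .
\]
By \eqref{EL}, $\Lambda(v)\ge0$ whenever $D^2v\ge0$. Hence the convex set $\{(D^2v,\Lambda(v)):v\in\mathcal A\}$ does not meet the open cone $\{(N,b):N>0,\ b<0\}$ in $C(\bar\Omega\times J;\mathrm{Sym}_n)\times\R$. By the Hahn--Banach theorem there are a number $c\ge0$ and a matrix-valued measure $\bZ\ge0$, not both zero, such that
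\[
c\,\Lambda(v)\ge\int D^2v:\mathrm d\bZ\qquad\text{for all }v\in\mathcal A .
\]
If $c=0$, the choice $v=|x|^2/2$ would give $\bZ=0$. So we may take $c=1$. With $\bW:=W\dd x\dd t+\bZ$ we obtain
\begin{equation}\label{mult}
\int_{\bar\Omega\times J}D^2v:\mathrm d\bW\le\int_J\Big(n|\Omega|+L(v)-L(u)+\la u_t,v-u\ra\Big)\dd t\qquad\text{for all }v\in\mathcal A .
\end{equation}

\medskip\noindent{\bf Step 2. The equation.}
Replace $v$ by $v+s\vph$ in \eqref{mult}, where $\vph$ is smooth with compact support. Since $s\in\R$ is arbitrary, the coefficients of $s$ on the two sides agree. By \eqref{Lcomp}, this says that $u_t-\bar S=\pd_{ij}\bW^{ij}$.

\medskip\noindent{\bf Step 3. The singular part.}
Define $u_k(\cdot,t)$ by \eqref{uk}, so that $u_k\in\mathcal A$. Then \eqref{mult}, Lemma \ref{approx} and Fatou's lemma give
\[
\limsup_k\int D^2u_k:\mathrm d\bW\le n|\Omega||J|\le\liminf_k\iint W:D^2u_k\dd x\dd t .
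\]
Hence $\int D^2u_k:\mathrm d\bZ\to0$. Also, the nonnegative functions $W:D^2u_k$ converge to $n$ a.e.\ and their integrals converge, so they converge in $L^1$. This proves (iii) for the functions $u_k-\bar St$. Fatou's lemma finally gives $\bZ_\|:M=0$ a.e. Since $M>0$, we conclude that $\bZ_\|=0$.
\end{proof}

\section{Smoothness of flat measure solutions}\label{secEps}

For $z=(x,t)$ let $Q_r(z):=B_r(x)\times(t-r^4,t+r^4)$, and let $Q_r:=Q_r(0)$. In this section constants depend only on $n$, unless indicated otherwise. If $u$ is a measure solution, then so is
\begin{equation}\label{scale}
r^{-2}(u-\ell)(x_0+rTx,\ t_0+r^4t)
\end{equation}
for every $r>0$, every invertible matrix $T$ and every affine function $\ell$ of $x$. The measure $\bW$ is replaced by the rescaling of $T^{-1}\bW T^{-\top}$.

\begin{thm}\label{epsreg}
There is $\vep_0>0$ with the following property. Let $(u,\bW)$ be a measure solution in $Q_3$ with $|u-|x|^2/2|\le\vep_0$. Then $u$ is smooth in $Q_{1/8}$, and there
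\[
\tfrac12I\le D^2u\le2I,\qquad \bW=(D^2u)^{-1}\dd x\dd t,\qquad \|u\|_{C^m(Q_{1/8})}\le C_m\quad\text{for all }m .
\]
\end{thm}

The proof rests on an energy inequality and a decay lemma.

\subsection{The energy inequality}
We call a quadratic polynomial $q(x)$ \emph{admissible} if $A:=D^2q$ satisfies $\frac14I\le A\le4I$. For such $q$ set $v:=u-q$ and
\[
\bE_A:=\bW+A^{-1}(D^2u)A^{-1}-2A^{-1},\qquad \be_A:=A:\bE_A=A:\bW+A^{-1}:D^2u-2n .
\]
Here and below, functions are identified with measures by means of $\mathrm dx\dd t$. Let $\mu_1,\dots,\mu_n$ be the eigenvalues of $A^{-1/2}MA^{-1/2}$. The density of $A^{1/2}\bE_AA^{1/2}$ has eigenvalues $\mu_i+\mu_i^{-1}-2$. So $\bE_A\ge0$, and $\be_A$ has density $e=\sum_i(\mu_i+\mu_i^{-1}-2)$. For $\mu>0$ and $y=\mu+\mu^{-1}-2$ we have
\begin{equation}\label{elem}
|\mu-1|\le\sqrt y+y,\qquad|\mu^{-1}-1|\le\sqrt y+y .
\end{equation}
The singular parts of $\bW$ and $D^2u$ are dominated by $C\be_A$. Therefore
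\begin{equation}\label{dom}
|\bW-A^{-1}|+|D^2u-A|\le C\big(\sqrt e+\be_A\big),\qquad|\bE_A|\le C\be_A .
\end{equation}
The equation takes the form
\begin{equation}\label{lin}
v_t+(A^{-1}:D^2)^2v=\pd_{ij}\bE_A^{ij}.
\end{equation}
If $A'$ is the Hessian of another admissible polynomial, then
\[
\be_{A'}-\be_A=(A'-A):(\bW-A^{-1})+(A'^{-1}-A^{-1}):(D^2u-A)+\big(A':A^{-1}+A'^{-1}:A-2n\big).
\]
The last bracket is $O(|A'-A|^2)$, so \eqref{dom} gives
\begin{equation}\label{change}
\be_{A'}\le C\big(\be_A+|A'-A|^2\big).
\end{equation}

We use the two quantities
\[
\Phi(r,q):=r^{-n-4}\Big(\sup_{|t|<r^4}\int_{B_r}v^2\dd x+\be_A(Q_r)\Big),\qquad
\Psi(r,q):=r^{-n-8}\int_{Q_r}v^2\dd x\dd t .
\]
Both are invariant under \eqref{scale} with $T=I$. We call $\Phi$ the \emph{excess}.

Convex functions that converge in $L^2(B_1)$ to a $C^1$ function converge to it in $W^{1,\infty}_{\rm loc}$. By compactness there is thus a nondecreasing function $\omega$ with $\omega(0+)=0$ such that
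\begin{equation}\label{modulus}
\|u-q\|_{W^{1,\infty}(B_{3/4})}\le\omega\Big(\int_{B_1}(u-q)^2\dd x\Big)
\end{equation}
for every convex $u$ on $B_1$ and every admissible $q$.

\begin{lem}\label{cacc}
Let $(u,\bW)$ be a measure solution in $Q_1$, let $q$ be admissible, and put $\bar\omega:=\omega\big(\sup_{|t|<1}\int_{B_1}v^2\dd x\big)$. Then
\[
\Phi(\tfrac12,q)+\int_{Q_{1/2}}|Dv|^2\dd x\dd t\le C\,\Psi(1,q)+C\,\bar\omega\,\be_A(Q_1).
\]
\end{lem}

\begin{proof}
Write $R:=\Psi(1,q)+\bar\omega\,\be_A(Q_1)$. Take $\zeta\in C_c^\infty(B_{3/4}\times(-1,1))$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q_{1/2}$. Let $\chi(t)$ be smooth and nonincreasing with values in $[0,1]$, and let $v_k:=u_k-q$. By mollification, the equation may be tested with $\chi\zeta^4v_k$. Constant matrices integrate to zero against $D^2(\zeta^4v_k)$, so
\[
\int v_t\,\chi\zeta^4v_k=\int\chi\,D^2(\zeta^4v_k):\mathrm d(\bW-A^{-1}).
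\]
By Definition \ref{defms}(iii), the term in which both derivatives fall on $v_k$ satisfies
\[
\int\chi\zeta^4(D^2u_k-A):\mathrm d(\bW-A^{-1})\longrightarrow-\int\chi\zeta^4\dd\be_A .
\]
By \eqref{dom}, the other terms are bounded by
\[
C\int\big(\zeta^3|Dv_k|+\zeta^2|v_k|\big)\,\mathrm d\big(\sqrt e+\be_A\big).
\]
We have $Dv_k\to Dv$ a.e. Limits of subgradients are subgradients, so \eqref{modulus} shows that $|v_k|+|Dv_k|\le C\bar\omega+o(1)$ uniformly on the support of $\zeta$. Letting $k\to\infty$ and integrating by parts in $t$, we find
\[
-\frac12\int\chi'\zeta^4v^2+\int\chi\zeta^4\dd\be_A\le C\int\sqrt e\,\big(\zeta^3|Dv|+\zeta^2|v|\big)+CR .
\]
Take $\chi\equiv1$, and also let $\chi$ tend to the indicator of $\{t<t'\}$ for each $t'$. Young's inequality then gives
\begin{equation}\label{c1}
\sup_t\int\zeta^4v^2\dd x+\int\zeta^4\dd\be_A\le C\int\zeta^2|Dv|^2+CR .
\end{equation}
Next we integrate by parts in $x$ and use \eqref{dom} and \eqref{modulus}. For any $\kappa>0$,
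\begin{equation}\label{c2}
\int\zeta^2|Dv|^2=-\int\zeta^2v\dd(\Delta v)+\frac12\int v^2\Delta(\zeta^2)
\le C\int\zeta^2|v|\sqrt e+CR\le\kappa\int\zeta^4\dd\be_A+C_\kappa R .
\end{equation}
For small $\kappa$, \eqref{c1} and \eqref{c2} prove the lemma.
\end{proof}

\subsection{Decay of the excess}

\begin{lem}\label{decay}
There are $\theta\in(0,\frac18)$, $\delta_0>0$ and $C_0$ with the following property. Let $(u,\bW)$ be a measure solution in $Q_1$, and let $q$ satisfy $\frac12I\le D^2q\le2I$ and $\Phi(1,q)\le\delta_0$. Then there is an admissible $q'$ with
\[
|D^2q'-D^2q|\le C_0\sqrt{\Phi(1,q)},\qquad\Phi(\theta,q')\le\theta\,\Phi(1,q).
\]
\end{lem}

\begin{proof}
The constants $\theta$ and $C_0$ will be fixed below in terms of $n$. If no $\delta_0$ works, there are counterexamples $u^{(j)},q_j$ with $0<\vep_j^2:=\Phi_j(1,q_j)\to0$ and $A_j:=D^2q_j\to A$. Let $w_j:=(u^{(j)}-q_j)/\vep_j$.

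We have $\sup_t\int_{B_1}w_j^2\le1$. By Lemma \ref{cacc}, $Dw_j$ is bounded in $L^2(Q_{1/2})$. By \eqref{lin} and \eqref{dom},
\[
\pd_tw_j+(A_j^{-1}:D^2)^2w_j=\pd_{kl}G_j^{kl},\qquad|G_j|(Q_1)\le C\vep_j .
\]
Thus $\pd_tw_j$ is bounded in $L^1_tH^{-m}_x$ for large $m$. By the Aubin--Lions--Simon lemma \cite[Corollary 4]{Simon}, a subsequence converges in $L^2(Q_{1/2})$. Its limit $w$ solves $w_t+(A^{-1}:D^2)^2w=0$, and $\|w\|_{L^2(Q_{1/2})}\le C$.

Let $p$ be the second-order Taylor polynomial of $w(\cdot,0)$ at the origin. Interior estimates for this constant coefficient equation show that $\|p\|_{C^2(B_1)}\le C_0$ and that $|w-p|\le Cr^3$ on $Q_r$ for $r\le\frac14$. This fixes $C_0$.

Set $q_j':=q_j+\vep_jp$, which is admissible for large $j$. By \eqref{change},
\[
\Phi_j(2\theta,q_j')\le C\theta^{-n-4}\vep_j^2\to0 .
\]
Apply Lemma \ref{cacc} to $q_j'$, after rescaling $Q_{2\theta}$ to $Q_1$. The term containing $\bar\omega$ is $o(\vep_j^2)$. Hence
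\[
\limsup_j\vep_j^{-2}\Phi_j(\theta,q_j')\le C\theta^{-n-8}\int_{Q_{2\theta}}|w-p|^2\le C_1\theta^2 ,
\]
where $C_1$ depends only on $n$. If $\theta$ was chosen with $C_1\theta<1$, this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{epsreg}}
Let $q_0:=|x|^2/2$ and suppose that $|u-q_0|\le\vep\le\frac14$ in $Q_3$.

\medskip\noindent{\bf Step 1. A bound for the mass of $\bW$.}
We use a cutoff built from the solution. Let $\phi:=1+|x|^2/4-u$ and $\phi_k:=1+|x|^2/4-u_k$. Then $\phi\ge\frac12$ for $|x|\le1$, and $\phi\le-\frac14$ for $|x|\ge\frac52$. Take $\chi\in C_c^\infty(-2,2)$ with $\chi\ge0$ and $\chi=1$ on $(-1,1)$. For large $k$ we may test the equation with $\chi(t)(\phi_k)_+^3$, extended by zero outside $B_{5/2}$. We have
\[
D^2(\phi_k)_+^3\ge3(\phi_k)_+^2\big(\tfrac12I-D^2u_k\big).
\]
Since $\bW\ge0$, Definition \ref{defms}(iii) gives in the limit
\[
\frac32\int\chi\phi_+^2\dd(\tr\bW)\le3n\int\chi\phi_+^2+\int\chi u_t\phi_+^3=3n\int\chi\phi_+^2+\frac14\int\chi'\phi_+^4\le C .
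\]
Also $\Delta u(Q_1)\le C$, because $u$ is convex and bounded. Hence $\be_I(Q_1)\le C$, and Lemma \ref{cacc} gives
\[
\Phi_0:=\Phi(\tfrac12,q_0)\le C\vep^2+C\omega(C\vep^2).
\]
So $\Phi_0$ is as small as we wish when $\vep$ is small.

\medskip\noindent{\bf Step 2. H\"older continuity of the Hessian.}
Let $z\in Q_{1/4}$. Then $Q_{1/4}(z)\subset Q_{1/2}$, so the excess of $q_0$ on $Q_{1/4}(z)$ is at most $C\Phi_0$. Apply Lemma \ref{decay} successively on the cylinders $Q_{\theta^j/4}(z)$. We obtain polynomials $q_j$ whose excess on these cylinders is at most $C\theta^j\Phi_0$, and
\[
|D^2q_{j+1}-D^2q_j|\le C\sqrt{\theta^j\Phi_0}.
\]
For small $\Phi_0$ all the Hessians stay between $\frac12I$ and $2I$, so the iteration never stops. They converge to a matrix $A(z)$. By \eqref{dom},
\begin{equation}\label{camp}
r^{-n-4}\big(|D^2u-A(z)|+|\bW-A(z)^{-1}|\big)(Q_r(z))\le C\sqrt{r\Phi_0}\qquad\text{for }0<r\le\tfrac14 .
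\end{equation}
Comparing overlapping cylinders shows that $A$ is $C^{1/2}$ for the parabolic distance. By \eqref{camp}, the averages of $D^2u$ and $\bW$ over $Q_r(z)$ converge uniformly to $A(z)$ and $A(z)^{-1}$. These averages also converge weakly-$*$ to the measures themselves. So in $Q_{1/4}$ we have $D^2u=A$ and $\bW=A^{-1}$, with no singular parts.

\medskip\noindent{\bf Step 3. Higher derivatives.}
Now $u_t=\pd_{ij}u^{ij}$ in $Q_{1/4}$. A spatial difference quotient of $u$ with increment $h$ solves \eqref{schauder} with $g=0$ and
\[
a^{ijkl}=\int_0^1(A_s^{-1})^{ik}(A_s^{-1})^{jl}\dd s,\qquad A_s:=(1-s)D^2u+sD^2u(\cdot+h).
\]
These coefficients are uniformly elliptic and uniformly $C^{1/2}$. So $D^3u\in C^{1/2}$ in a smaller cylinder. If $D^mu\in C^{1/2}$ with $m\ge3$, the difference quotients of $D^{m-2}u$ solve \eqref{schauder} with $g$ bounded in $C^{1/2}$. Thus $D^{m+1}u\in C^{1/2}$ in a smaller cylinder. By induction all spatial derivatives are bounded and continuous in $Q_{1/8}$. The equation then gives the time derivatives. \qed

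\section{Size of the singular set}\label{secDim}

\begin{thm}\label{partial}
Let $u$ be the variational inequality solution with $u^0\in\CC$. For every $t>0$,
\[
\dim_{\mathcal H}\Sigma_t\le n-1\quad\text{in case (P)},\qquad\dim_{\mathcal H}\Sigma_t\le n-\tfrac32\quad\text{in case (T)}.
\]
A negative bound means that the set is empty.
\end{thm}

In action-angle coordinates, the flow is therefore a smooth K\"ahler metric on an open dense set of full volume at every positive time. In case (T) the theorem also shows that $D^2u(t)$ has no singular part, because the derivative of a BV function does not charge $\mathcal H^{n-1}$-null sets.

\subsection{A translation estimate}
Fix $t>0$, write $u$ for $u(t)$, and choose $\xi\in\pd\F(u)$. Constants may now depend on $u$, $\xi$ and the compact sets involved. Define
\[
A_r(x):=\frac{D^2u(B_r(x))}{|B_r|},\qquad W_r(x):=\frac1{|B_r|}\int_{B_r(x)}W\dd y,\qquad\Theta_r:=W_r:A_r-n .
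\]

\begin{lem}\label{transl}
Let $K\subset\Omega$ be compact. Let $0<\beta<1$ in case (P), and $\beta=\frac32$ in case (T). Then $\Theta_r\ge0$. For small $r$, every family of disjoint balls $B_r(x_i)$ with centers in $K$ satisfies
\[
\sum_ir^n\Theta_r(x_i)\le Cr^\beta .
\]
\end{lem}

\begin{proof}
Let $m:=\log\det M$. Since $M$ and $M^{-1}$ are locally integrable, $m\in L^p_{\rm loc}$ for every $p<\infty$.

\medskip\noindent{\bf Step 1. Reduction to translates.}
Let $B=B_r(x_i)$, and regard $W(x)$ as a constant matrix for each fixed $x$. The logarithmic terms cancel in the following double integral, so
\[
\Theta_r(x_i)=|B|^{-2}\int_B\Gamma_{W(x)}(u)(B)\dd x\le|B|^{-2}\int_B\Gamma_{W(x)}(u)(B_{2r}(x))\dd x .
\]
In particular $\Theta_r\ge0$. For $|h|<2r$ and $0<\delta<r$ let
\[
\hat u:=(u*\eta_\delta)(\cdot+h),\qquad N_h:=D^2\hat u .
\]
Proposition \ref{lsc} gives
\[
\Gamma_{W(x)}(u)(B_{2r}(x))\le\liminf_{\delta\to0}\int_{|h|<2r}\gamma\big(W(x),N_h(x)\big)\dd h .
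\]
By Fatou's lemma and Fubini's theorem, it suffices to prove that
\begin{equation}\label{goal}
\int_{K'}\gamma(W,N_h)\dd x\le Cr^\beta
\end{equation}
uniformly in $h$ and $\delta$, for each compact $K'\subset\Omega$. We will use Jensen's inequality in the form
\begin{equation}\label{jensen}
\log\det(WN_h)\ge(m*\eta_\delta)(\cdot+h)-m .
\end{equation}

\medskip\noindent{\bf Step 2. Case (T).}
Let $f=u-u_*$ and
\[
v:=u_*+\tfrac12\big((f*\eta_\delta)(\cdot+h)+(f*\eta_\delta)(\cdot-h)\big).
\]
Since $f$ is Lipschitz, $|v-u|\le Cr$. The function $v-u$ is an average of symmetric second differences of $f$, and $D^2f$ is a finite measure, so $\|v-u\|_{L^1}\le Cr^2$. Hence $\|v-u\|\le Cr^{3/2}$. The right side of \eqref{jensen} has integral zero over the torus. Therefore \eqref{EL} gives
\[
\int\big(\gamma(W,N_h)+\gamma(W,N_{-h})\big)\dd x\le2\int(W:D^2v-n)\dd x\le2\|\xi\|\,\|v-u\|\le Cr^{3/2}.
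\]

\medskip\noindent{\bf Step 3. Case (P).}
Translates do not belong to $\CC$, so we glue $\hat u$ to $u$ by a regularized maximum. It suffices to treat $K'=\bar B_R(x_0)$ with $\bar B_{4R}(x_0)\subset\Omega$. All balls in this step are centered at $x_0$. For small $r$ we have $|\hat u-u|\le C_2r$ on $B_{3R}$. Let
\[
\psi:=(C_2+1)R^{-2}\big(|x-x_0|^2-2R^2\big),\qquad\sigma:=\frac{\hat u-u}{r}-\psi\quad\text{on }B_{3R}.
\]
Then $\sigma\ge1$ on $B_R$ and $\sigma<0$ on $B_{3R}\setminus B_{2R}$. Fix a smooth convex function $g$ with $g=0$ on $(-\infty,0]$ and $g'=1$ on $[1,\infty)$. Define
\[
v:=u+r\psi+rg(\sigma),\qquad\lambda:=g'(\sigma),
\]
where $g(\sigma)$ and $\lambda$ are extended by zero outside $B_{2R}$.

The function $(a,b)\mapsto a+rg((b-a)/r)$ is convex and nondecreasing in each variable. On $B_{3R}$, $v$ is its composition with the convex functions $u+r\psi$ and $\hat u$. Hence $v$ is convex in $\Omega$, and the chain rule gives
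\[
(D^2v)_\|\ge(1-\lambda)M+\lambda N_h\qquad\text{a.e.}
\]
Moreover $\|v-u\|\le Cr$, and $|L(v)-L(u)|\le Cr$ by \eqref{Lcomp}. So \eqref{EL} yields
\begin{equation}\label{t1}
\int\lambda\,(W:N_h-n)\dd x\le Cr .
\end{equation}

Since $Du\in BV_{\rm loc}$, we have $\|D\hat u-Du\|_{L^1(B_{3R})}\le Cr$. Hence $\|D\lambda\|_{L^1}\le C$. It follows that $\lambda':=(\lambda*\eta_\delta)(\cdot-h)-\lambda$ satisfies $|\lambda'|\le1$ and $\|\lambda'\|_{L^1}\le Cr$. Its support lies in $B_{3R}$. By \eqref{jensen} and H\"older's inequality,
\begin{equation}\label{t2}
\int\lambda\log\det(WN_h)\dd x\ge\int\lambda'm\dd x\ge-\|\lambda'\|_{L^{1/\beta}}\|m\|_{L^{1/(1-\beta)}(B_{3R})}\ge-Cr^\beta .
\end{equation}
Subtracting \eqref{t2} from \eqref{t1} gives $\int\lambda\,\gamma(W,N_h)\le Cr^\beta$. Since $\gamma\ge0$ and $\lambda=1$ on $B_R$, this proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{partial}}
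Fix $t_0>0$, a compact set $K\subset\Omega$, an exponent $\beta$ as in Lemma \ref{transl}, and $0<\kappa<\beta$. The quantities $A_r$ and $\Theta_r$ are taken at time $t_0$, and $r$ runs through small powers of $\frac12$.

\medskip\noindent{\bf Step 1. The exceptional set.}
Let $G_r$ be the set of $x\in K$ at which
\[
\Theta_r(x)>r^\kappa\qquad\text{or}\qquad r^{-n}\int_{Q_r(x,t_0)}u_t^2>r^{2\kappa}.
\]
Choose a maximal family of disjoint balls of radius $r$ with centers in $G_r$. By Lemma \ref{transl}, at most $Cr^{\beta-\kappa-n}$ centers satisfy the first inequality. Since $\|u_t\|$ is bounded near $t_0$, at most $Cr^{4-2\kappa-n}\le Cr^{\beta-\kappa-n}$ centers satisfy the second. The doubled balls cover $G_r$. Hence the set $G$ of points that lie in infinitely many $G_r$ has Hausdorff dimension at most $n-\beta+\kappa$, and it is empty if this number is negative. It remains to show that $\Sigma_{t_0}\cap K\subset G$, because we can then let $\kappa\to0$, and $\beta\to1$ in case (P).

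\medskip\noindent{\bf Step 2. Convergence of the Hessian averages.}
Let $x_0\in K\setminus G$ and write $A_r=A_r(x_0)>0$. The average over $B_r(x_0)$ of the measure
\[
A_r:W+A_r^{-1}:D^2u-2n
\]
equals $\Theta_r(x_0)$, which is at most $r^\kappa$ for small $r$. Apply \eqref{elem} to the eigenvalues of $A_r^{-1/2}MA_r^{-1/2}$. We obtain
\[
|B_r|^{-1}\,\big|A_r^{-1/2}(D^2u)A_r^{-1/2}-I\big|(B_r(x_0))\le Cr^{\kappa/2},
\]
with $C$ depending only on $n$. In particular
\[
(1-Cr^{\kappa/2})A_r\le A_{r/2}\le(1+Cr^{\kappa/2})A_r .
\]
These errors are summable. So $A_r$ converges to a matrix $A>0$, and
\begin{equation}\label{leb}
r^{-n}\,|D^2u(t_0)-A|(B_r(x_0))\to0 .
\end{equation}

\medskip\noindent{\bf Step 3. Flatness.}
Let $v_r$ be the rescaling \eqref{scale} of $u-\bar St$ at $(x_0,t_0)$ with $T=I$. By \eqref{leb} and the Poincar\'e inequality, the affine function $\ell$ can be chosen so that $v_r(\cdot,0)\to\frac12x\cdot Ax$ in $L^1(B_1)$. Furthermore,
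\[
\int_{Q_1}|\pd_tv_r|^2=r^{-n}\int_{Q_r(x_0,t_0)}(u_t-\bar S)^2\to0 .
\]
So the $L^1(B_1)$ convergence is uniform for $|t|<1$. By convexity, $v_r\to\frac12x\cdot Ax$ uniformly on $B_{1/2}\times(-1,1)$. Apply \eqref{scale} once more, with $T=A^{-1/2}$ and a fixed small radius. For small $r$, Theorems \ref{measure} and \ref{epsreg} then show that $(x_0,t_0)\notin\Sigma$. \qed

\section{Large time behavior}\label{secLong}

\subsection{Complex tori}

\begin{thm}\label{torus}
In case (T) there are constants $T$, $c>0$ and $C_m$, depending only on $n$ and $m$, with the following property. For every $u^0\in\CC$, the variational inequality solution is a smooth Calabi flow on $X\times[T,\infty)$, and
\[
\Big\|u(t)-u_*-\int_\Omega(u^0-u_*)\dd x\Big\|_{C^m(\Omega)}\le C_me^{-ct}\qquad\text{for }t\ge T .
\]
Here $T$ and $c$ do not depend on $m$. In particular, every invariant Calabi flow on $X$ that is smooth for all time converges exponentially to the flat metric.
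\end{thm}

\begin{proof}
Let $f=u-u_*$. Adding a constant does not change $\F$, so $\int f$ is conserved, and we may assume that it is zero. Since $f$ is periodic and $D^2f\ge-I$, we have $|f|+|Df|\le C(n)$.

For $\mu>0$ and $y=\mu-1-\log\mu$ we have $|\mu-1|\le C(\sqrt y+y)$. Hence $|\Delta f|\le C(\sqrt{\gamma(I,M)}+\Gamma_I(u))$. By the Poincar\'e inequality,
\[
\|f\|^2\le\|Df\|^2=-\int f\dd(\Delta f)\le C\|f\|\sqrt{\F(u)}+C\F(u).
\]
So $\|f\|^2\le C\F(u)$. Taking $v=u_*$ in \eqref{vi} gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|f\|^2\le-\F(u)\le-C^{-1}\|f\|^2 .
\]
Together with the Lipschitz bound, this yields $\|f(t)\|_{L^\infty}\le Ce^{-2ct}$ with constants depending only on $n$.

For $t_0\ge T(n)$ and any $x_0$, the function $u$ differs on $Q_3(x_0,t_0)$ from $|x-x_0|^2/2$ by an affine function of $x$ and an error of at most $\vep_0$. By Theorems \ref{measure} and \ref{epsreg}, $u$ is a smooth solution for $t\ge T$, with $\frac12I\le D^2u\le2I$ and with uniform bounds on all derivatives of $f$. The interpolation inequality $\|f\|_{C^m}\le C_m\|f\|_{L^\infty}^{1/2}\|f\|_{C^{2m}}^{1/2}$ gives the decay. The last statement follows from Theorem \ref{exist}.
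\end{proof}

\subsection{Toric manifolds}
Recall that $w\in\Ss$ is \emph{extremal} if $\vartheta:=S(w)-\bar S$ is affine. Constant scalar curvature is the case $\vartheta=0$.

\begin{thm}\label{toric}
In case (P), suppose that $w\in\Ss$ is extremal, and let $u^0\in\CC$. There is an affine function $b$ with the following property. For every compact $K\subset\Omega$ we have $\Sigma_t\cap K=\emptyset$ for all large $t$, and $u(t)+t\vartheta\to w+b$ in $C^\infty(K)$ as $t\to\infty$.
\end{thm}

\begin{proof}
Adding an affine function to $u$ changes $\F(u)$ by a constant independent of $u$, so it does not change $\pd\F(u)$. Hence $\tilde u:=u+t\vartheta$ is the gradient flow of $\F-\la\vartheta,\cdot\ra$. By \eqref{bregman}, $w$ minimizes this functional, and every minimizer has Hessian measure $D^2w$. By Theorem \ref{brezis}, $\tilde u(t)$ converges weakly in $L^2$ to $w+b$ for some affine $b$. By convexity the convergence is locally uniform.

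Fix $x_0\in\Omega$ and let $T=(D^2w(x_0))^{-1/2}$. For $t_0$ large, write
\[
u-\bar St=(w+b)+(\tilde u-w-b)-(t-t_0)(\vartheta+\bar S)-t_0(\vartheta+\bar S).
\]
Apply \eqref{scale} at $(x_0,t_0)$. We take for $\ell$ the first-order Taylor polynomial of $w+b$ at $x_0$, plus the last term above. On $Q_3$ the rescaled function differs from $|x|^2/2$ by at most
\[
Cr+Cr^{-2}\sup|\tilde u-w-b|,
\]
where the supremum is over the original cylinder. Fix $r$ so that the first term is at most $\vep_0/2$. For all large $t_0$ the second term is also at most $\vep_0/2$. Theorem \ref{epsreg} now gives smoothness, and uniform bounds on all derivatives of $\tilde u$, in a fixed neighborhood of $x_0$. We conclude by covering $K$ with finitely many such neighborhoods.
\end{proof}

The restriction to compact subsets cannot be removed when $n\ge3$. Fix a vertex $p$ of $\Omega$, let $\ell_1,\dots,\ell_n$ be the defining functions that vanish at $p$, and set $\tau:=\ell_1+\dots+\ell_n$. Then $\tau>0$ on $\bar\Omega\setminus\{p\}$.

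\begin{thm}\label{never}
In case (P) let $n\ge3$, $1<\alpha<n/2$, $w\in\Ss$ and $\vep>0$. Then $u^0:=w+\vep\tau^{-\alpha}$ belongs to $\CC$ and $\F(u^0)<\infty$. For all small $\delta$ and all $t\ge0$, the variational inequality solution satisfies
\begin{equation}\label{cusp}
\sup_{\{\tau<\delta\}}u(\cdot,t)\ge\vep\delta^{-\alpha}-C\Big(1+\frac t\delta\Big).
\end{equation}
In particular $u(t)$ is unbounded for every $t\ge0$.
\end{thm}

\begin{proof}
Since $D^2u_*\ge\sum_{a\le n}D\ell_a\otimes D\ell_a/\ell_a$, we have $H:D\tau\otimes D\tau\le\tau$. Also $|\{\tau<\delta\}|=c\delta^n$ for small $\delta$. Adding a convex function $\vph\in L^2$ increases the determinant, so \eqref{FL} gives
\begin{equation}\label{addconvex}
\F(v+\vph)\le\F(v)+\int H:\mathrm dD^2\vph+\la S_*-\bar S,\vph\ra\qquad\text{whenever }\F(v)<\infty .
\end{equation}
The function $\tau^{-\alpha}$ is convex, and it lies in $L^2$ because $2\alpha<n$. Moreover $H:D^2\tau^{-\alpha}\le C\tau^{-\alpha-1}$, which is integrable because $\alpha+1<n$. Thus $\F(u^0)<\infty$.

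Now take $\vph:=(\delta-\tau)_+^2$. It is convex, $\int\vph=c'\delta^{n+2}$, and $\int H:D^2\vph\le C\delta^{n+1}$. Using $v=u+\vph$ in \eqref{vi}, and then \eqref{addconvex}, we get $\la u_t,\vph\ra\ge-C\delta^{n+1}$ for a.e. $t$. Hence
\[
\la u(t),\vph\ra\ge\la u^0,\vph\ra-Ct\delta^{n+1}.
\]
Dividing by $\int\vph$ gives \eqref{cusp}, since $w$ is bounded. Because $\alpha>1$, the right side of \eqref{cusp} tends to $+\infty$ as $\delta\to0$ for each fixed $t$.
\end{proof}

The Legendre transform preserves the uniform distance, so the K\"ahler potentials of these flows are unbounded at all times. Their initial metrics are smooth away from a single fixed point of the torus action, and by Lemma \ref{approx} such initial data are dense in $\CC$. In particular, in the Fubini--Study class of $\mathbb{CP}^3$ there are weak Calabi flows of finite energy that converge smoothly on compact subsets of the open polytope and yet are never smooth on $X$.

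\begin{thebibliography}{99}

\bibitem{Abreu} M. Abreu, K\"ahler geometry of toric varieties and extremal metrics, \emph{Internat. J. Math.} 9 (1998), 641--651.

\bibitem{AG} G. Anzellotti and M. Giaquinta, Convex functionals and partial regularity, \emph{Arch. Rational Mech. Anal.} 102 (1988), 243--272.

\bibitem{BDL} R. Berman, T. Darvas and C. H. Lu, Convexity of the extended K-energy and the large time behavior of the weak Calabi flow, \emph{Geom. Topol.} 21 (2017), 2945--2988.

\bibitem{Brezis} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem{Bruck} R. E. Bruck, Asymptotic convergence of nonlinear contraction semigroups in Hilbert space, \emph{J. Funct. Anal.} 18 (1975), 15--26.

\bibitem{Calabi} E. Calabi, Extremal K\"ahler metrics, in \emph{Seminar on Differential Geometry}, Ann. of Math. Stud. 102 (1982), 259--290.

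\bibitem{CC} X. Chen and J. Cheng, On the constant scalar curvature K\"ahler metrics (I): a priori estimates, \emph{J. Amer. Math. Soc.} 34 (2021), 909--936.

\bibitem{CH} X. Chen and W. He, On the Calabi flow, \emph{Amer. J. Math.} 130 (2008), 539--570.

\bibitem{CHS} X. Chen, H. Huang and L. Sheng, The interior regularity of the Calabi flow on a toric surface, arXiv:1302.1627.

\bibitem{Don02} S. K. Donaldson, Scalar curvature and stability of toric varieties, \emph{J. Differential Geom.} 62 (2002), 289--349.

\bibitem{Don04} S. K. Donaldson, Conjectures in K\"ahler geometry, in \emph{Strings and Geometry}, Clay Math. Proc. 3 (2004), 71--78.

\bibitem{DZ} H. Dong and H. Zhang, Schauder estimates for higher-order parabolic systems with time irregular coefficients, \emph{Calc. Var. Partial Differential Equations} 54 (2015), 47--74.

\bibitem{Evans} L. C. Evans, Quasiconvexity and partial regularity in the calculus of variations, \emph{Arch. Rational Mech. Anal.} 95 (1986), 227--252.

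\bibitem{FH} R. Feng and H. Huang, The global existence and convergence of the Calabi flow on $\mathbb C^n/\mathbb Z^n+i\mathbb Z^n$, \emph{J. Funct. Anal.} 263 (2012), 1129--1146.

\bibitem{GLLX} Y. Gao, J.-G. Liu, X. Y. Lu and X. Xu, Maximal monotone operator theory and its applications to thin film equation in epitaxial growth on vicinal surface, \emph{Calc. Var. Partial Differential Equations} 57 (2018), Paper 55.

\bibitem{Guedj} V. Guedj, The metric completion of the Riemannian space of K\"ahler metrics, arXiv:1401.7857.

\bibitem{Guillemin} V. Guillemin, Kaehler structures on toric varieties, \emph{J. Differential Geom.} 40 (1994), 285--309.

\bibitem{HZ} W. He and Y. Zeng, The Calabi flow with rough initial data, \emph{Int. Math. Res. Not.} (2021).

\bibitem{Huang} H. Huang, On the extension and smoothing of the Calabi flow on complex tori, arXiv:1609.01834.

\bibitem{LWZ} H. Li, B. Wang and K. Zheng, Long-time existence of the Calabi flow on K\"ahler surfaces with bounded Sobolev constants, arXiv:2610.05217.

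\bibitem{LZZ} H. Li, L. Zhang and K. Zheng, Calabi flow with bounded $L^p$ scalar curvature, arXiv:2312.05816.

\bibitem{Lions} P.-L. Lions, Identification du c\^one dual des fonctions convexes et applications, \emph{C. R. Acad. Sci. Paris S\'er. I} 326 (1998), 1385--1390.

\bibitem{Mingione} G. Mingione, The singular set of solutions to non-differentiable elliptic systems, \emph{Arch. Ration. Mech. Anal.} 166 (2003), 287--301.

\bibitem{OAI} OpenAI, A finite-time singularity of Calabi flow on projective space, preprint, September 2026, github.com/openai/math.

\bibitem{Savin} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007), 557--578.

\bibitem{Simon} J. Simon, Compact sets in the space $L^p(0,T;B)$, \emph{Ann. Mat. Pura Appl.} 146 (1987), 65--96.

\bibitem{St1} J. Streets, Long time existence of minimizing movement solutions of Calabi flow, \emph{Adv. Math.} 259 (2014), 688--729.

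\bibitem{St2} J. Streets, The consistency and convergence of K-energy minimizing movements, \emph{Trans. Amer. Math. Soc.} 368 (2016), 5075--5091.

\bibitem{Sz} G. Sz\'ekelyhidi, Optimal test-configurations for toric varieties, \emph{J. Differential Geom.} 80 (2008), 501--523.

\bibitem{TW} N. S. Trudinger and X.-J. Wang, The affine Plateau problem, \emph{J. Amer. Math. Soc.} 18 (2005), 253--289.

\bibitem{ZZ} B. Zhou and X. Zhu, Minimizing weak solutions for Calabi's extremal metrics on toric manifolds, \emph{Calc. Var. Partial Differential Equations} 32 (2008), 191--217.

\end{thebibliography}

\end{document}
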